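\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hcap}{\operatorname{hcap}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\gve}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Half-plane capacity and area for rough\\ driving functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Loewner equation driven by a fractional Brownian motion of Hurst index $H<1/2$ almost surely generates a curve. The curve is space-filling, and yet at all times the complement of the hull has a boundary of class $C^\beta$ for every $\beta<1/(2H)$. This exponent is sharp. The half-plane capacity and the euclidean area of the hulls differ only by a $C^1$ change of time. The proof combines a deterministic energy bound for the backward flow with a martingale decomposition.
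\end{abstract}

\section{Introduction and results}

Let $\bbH$ be the upper half-plane and let $\lambda\colon[0,T]\to\bbR$ be continuous. The chordal Loewner equation with \emph{driving function} $\lambda$ is
\[
   \partial_t g_t(z)=\frac{2}{g_t(z)-\lambda(t)},\qquad g_0(z)=z .
\]
The points of $\bbH$ whose solution ceases to exist by time $t$ form the \emph{hull} $K_t$, and $g_t$ maps $D_t=\bbH\setminus K_t$ conformally onto $\bbH$. We write $f_t=g_t^{-1}$. Time is measured by half-plane capacity: $\hcap(K_t)=2t$. One says that $\lambda$ \emph{generates the curve} $\gamma$ if $D_t$ is the unbounded component of $\bbH\setminus\gamma[0,t]$ for every $t$. See \cite{L} for background.

A basic aim of the theory is to read these conformal data in euclidean terms. For the clock this was done by Rohde and Wong \cite{RW} and by Lalley, Lawler and Narayanan \cite{LLN}: the capacity of a hull is comparable to the area of its hyperbolic neighborhood of radius one. For the driving function, much is known when $\lambda$ is at least as regular as Brownian motion. A H\"older-$1/2$ norm less than $4$ gives a simple curve \cite{MR,Li}. A H\"older exponent $H\in(1/2,1)$ gives an arc of class $C^{H+1/2}$ \cite{W}. Multiples of Brownian motion give the SLE curves \cite{RS,LSW}. Here we treat the other side of the exponent $1/2$, beginning with its standard example.

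\begin{thm}\label{T1}
Let $B$ be a fractional Brownian motion of Hurst index $H<1/2$, let $\sigma>0$, and let $\varphi$ be any continuous function on $[0,T]$. Almost surely, the following hold for $\lambda=\varphi+\sigma B$.
\begin{itemize}
\item[(a)] $\lambda$ generates a curve $\gamma$. It fills the hulls, $K_t=\gamma[0,t]\cap\bbH$, and $\gamma[s,t]$ contains a disc whenever $s<t$.
\item[(b)] For every $t\in[0,T]$ and every $\beta<1/(2H)$, the map $f_t$ extends to a $C^\beta$ diffeomorphism of $\overline\bbH$ onto $\overline{D_t}$, with bounds that are uniform in $t$.
\end{itemize}
\end{thm}

Together with the results quoted above, this shows that fractional Brownian motion generates a curve for every $H\in(0,1)$. As far as we know, this was open for each $H<1/2$. Part (b) says that below the exponent $1/2$, a rougher driving function produces a \emph{smoother} hull. For these hulls, the hyperbolic neighborhood in the theorem of \cite{RW} can be dropped, and the comparison with the area $|\cdot|$ becomes an identity.

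\begin{thm}\label{T2}
In the setting of Theorem~\ref{T1}, almost surely the function $t\mapsto f_t'(\lambda(t))$ is continuous and has no zeros, and
\[
   |K_t|=2\pi\int_0^t|f_s'(\lambda(s))|^2\,ds\qquad(0\le t\le T).
\]
Moreover, uniformly as $t-s\downarrow0$,
\[
   \gamma(t)-\gamma(s)=f_s'(\lambda(s))\,\bigl(\lambda(t)-\lambda(s)\bigr)+o\bigl(\osc_{[s,t]}\lambda\bigr).
\]
\end{thm}

Thus $|K_t\setminus K_s|\asymp\hcap(K_t)-\hcap(K_s)$ with random constants, and $\gamma$ has the same modulus of continuity as $\lambda$ up to a constant factor. The exponent in Theorem~\ref{T1} cannot be increased.

\begin{thm}\label{T3}
Let $\lambda=\sigma B$ with $H<1/2$, and fix $t>0$. Almost surely, $\partial D_t$ is not a curve of class $C^\beta$ for any $\beta>1/(2H)$.
\end{thm}

We do not decide the case $\beta=1/(2H)$. Since $\varphi$ is arbitrary in Theorem~\ref{T1}, we can also describe the typical Loewner chain in the sense of prevalence \cite{HSY}.

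\begin{cor}\label{C}
A prevalent function in $C[0,T]$ generates a space-filling curve for which every $\partial D_t$ is of class $C^\infty$. That is, there is a Borel probability measure $\mu$ on $C[0,T]$ such that, for every $\varphi$, the function $\varphi+\omega$ has this property for $\mu$-almost every $\omega$.
\end{cor}

The mechanism can be seen at a single scale. At height $y$, the natural unit of time for the Loewner flow is $y^2$. In that time $\lambda$ travels a distance $y^{2H}\gg y$. The flow therefore sees essentially the occupation measure of $\lambda$, which is nearly uniform at scale $y$. A point needs about $y^{2-1/H}$ visits of $\lambda$ to double its height, so the relative error is of order $y^{1/(2H)-1}$. Part of this mechanism is deterministic.

\begin{thm}\label{T4}
Let $\lambda$ be H\"older continuous of order $\theta\in(0,1/2)$. Suppose that for some $\rho>3-4\theta$,
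\[
   \left|\int_s^te^{i\xi\lambda(u)}\,du\right|\le C\,\frac{|t-s|^{1/2}}{(1+|\xi|)^{\rho}}\qquad(s,t\in[0,T],\ \xi\in\bbR).
\]
Then the conclusions of Theorems~\ref{T1} and~\ref{T2} hold, with (b) valid for some $\beta>1$.
\end{thm}

Fractional Brownian paths satisfy this Fourier bound for all $\rho<1/(2H)$ by \cite{CG}, so Theorem~\ref{T4} applies to them when $H<1/4$. The full range $H<1/2$ and the sharp exponent need a probabilistic argument.

\begin{remark}
Other criteria for the existence of the curve concern driving functions of finite energy or finite variation \cite{FS,STW}, perturbations of Brownian motion \cite{FS,Y}, and L\'evy processes \cite{PS}. Space-filling curves with H\"older-$1/2$ driving functions were studied in \cite{LR}, and Peano curves with smooth initial images were constructed by hand in \cite{BM}. The replacement of a fast driving function by its occupation measure appears in \cite{APW}, for SLE$_\kappa$ as $\kappa\to\infty$.

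Our results are an instance of regularization by noise. The general theory of \cite{CG} treats drifts of regularity greater than $1-1/(2H)$. The drift $1/x$ has regularity $-1$, which again gives $H<1/4$. We reach the scaling threshold $H=1/2$ because the Loewner flow controls its own energy, see (\ref{E:energy}). The decomposition in Proposition~\ref{P:average} is modeled on L\^e's stochastic sewing lemma \cite{Le}, with the delayed conditioning used in \cite{G}. The passage from noise to prevalence follows \cite{GG}.
\end{remark}

\section{Proofs}

Throughout, $z=x+iy\in\bbH$, and primes denote derivatives in $z$. For $s\le t$ let $f_{s,t}=g_s\circ f_t$. This is the inverse Loewner map of $\lambda(s+\cdot)$ at time $t-s$. Thus $f_{0,t}=f_t$ and $f_{s,t}=f_{s,u}\circ f_{u,t}$. The corresponding hull $K_{s,t}$ lies in the rectangle $\lambda([s,t])\times(0,2\sqrt{t-s}\,]$. We will use the Poisson representation (see \cite{L,RW})
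\begin{equation}\label{E:poisson}
   f_{s,t}(z)-z=\frac1\pi\int_\bbR\frac{\Im f_{s,t}(\xi)}{\xi-z}\,d\xi,\qquad
   2(t-s)=\frac1\pi\int_\bbR\Im f_{s,t}(\xi)\,d\xi .
\end{equation}

For fixed $t$ and $z$, the \emph{backward flow} is $h_r=h_r(z)=f_{t-r,t}(z)$, $0\le r\le t$. Put
\[
   U_r=\lambda(t-r),\qquad Z_r=h_r-U_r,\qquad Y_r=\Im h_r,\qquad \psi_r=\log h_r' .
\]
The Loewner equation gives $y\le Y_r\le\sqrt{y^2+4r}$ and
\begin{equation}\label{E:flow}
   \partial_rh_r=-\frac2{Z_r},\qquad \psi_r=2\int_0^r\frac{du}{Z_u^2},\qquad \log\frac{Y_r}{y}=2\int_0^r\frac{du}{|Z_u|^2}.
\end{equation}
By the last identity and the Cauchy--Schwarz inequality, for $y\le1/2$,
\begin{equation}\label{E:energy}
   \int_0^t\frac{dr}{|Z_r|^2}\lesssim\log\frac1y,\qquad |h_v-h_u|\lesssim\Bigl(|v-u|\log\frac1y\Bigr)^{1/2},
\end{equation}
with constants depending only on $T$.

We also have $\partial_tf_{s,t}(z)=-2f_{s,t}'(z)/(z-\lambda(t))$. Together with (\ref{E:flow}) and Cauchy's estimates, this shows that $\log f'_{s,t}(z)$, each $f^{(m)}_{s,t}(z)$ with $m\ge1$, and their first partial derivatives in $s$, $t$ and $z$ are bounded by powers of $1/y$ for $y\le1/2$, independently of $\lambda$. We call these the \emph{polynomial bounds}.

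The first proposition reduces all the geometry to a conditional estimate for the second derivative.

\begin{prop}\label{P:geometry}
Let $\lambda$ be continuous and $0<\alpha<1$. Suppose that
\begin{equation}\label{E:hyp}
   |f_{s,t}''(z)|\le Cy^{\alpha-1}\quad\text{whenever } y\le1\text{ and }\max_{s\le u\le t}|\log f_{u,t}'(z)|\le1 .
\end{equation}
Then
\begin{equation}\label{E:logder}
   \sup_{\bbH}|\log f_{s,t}'|\lesssim(t-s)^{\alpha/4},
\end{equation}
and the conclusions of Theorems~\ref{T1} and~\ref{T2} hold, with (b) valid for $\beta=1+\alpha$.
\end{prop}

\begin{proof}
Let $\eta=(t-s)^{1/4}$ be small. By (\ref{E:flow}), $|\log f'_{u,t}(z)|\le2\eta^2$ for all $u\in[s,t]$ and $y\ge\eta$. Now move $z$ down a vertical line, starting at height $\eta$. As long as $\max_u|\log f'_{u,t}(z)|\le1$, we may integrate (\ref{E:hyp}) and obtain
\[
   \max_{s\le u\le t}|\log f'_{u,t}(z)|\le2\eta^2+eC\eta^\alpha/\alpha .
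\]
There is $r_0>0$ such that the right side is less than $1/2$ when $t-s\le r_0$. The value $1$ is then never reached, which proves (\ref{E:logder}) for such $s,t$.

For these $s,t$, the real part of $f_{s,t}'$ is bounded below, so $f_{s,t}$ is bi-Lipschitz on the convex set $\bbH$. The estimate in (\ref{E:hyp}) now holds at all points with $y\le1$, so $f_{s,t}$ is of class $C^{1+\alpha}$ on $\overline\bbH$. A general $f_{s,t}$ is a composition of a bounded number of such maps. This proves (\ref{E:logder}) and (b).

The functions $f_t$ and $\log f_t'$ are equicontinuous in $z$, and continuous in $t$ at interior points. Hence they are jointly continuous on $[0,T]\times\overline\bbH$. Since $\log f_t'(z)\to0$ as $z\to\infty$, uniformly in $t$, this function is even uniformly continuous in $(t,z)$.

In particular, $\gamma(t):=f_t(\lambda(t))$ is a curve. If $u\le t$, then $\gamma(u)\in\partial D_u$, so $\gamma(u)\notin D_t$. Conversely, let $z\in\bbH$ enter the hull at time $\tau$. Then $g_u(z)\to\lambda(\tau)$ along a sequence $u\uparrow\tau$, and $z=f_u(g_u(z))\to\gamma(\tau)$. Thus $K_t=\gamma[0,t]\cap\bbH$ and $K_t\setminus K_s\subset\gamma[s,t]$.

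Let $t-s$ be small, and write $f=f_{s,t}$, $\gve=\sup|f'-1|$ and $\ell=\osc_{[s,t]}\lambda$. By (\ref{E:logder}), $\gve\to0$ uniformly as $t-s\to0$. The curve $f(\bbR)$ is a graph of slope $O(\gve)$, and $K_{s,t}$ is the region between $\bbR$ and this graph. So $K_{s,t}$ contains a disc, and therefore so does $K_t\setminus K_s=f_s(K_{s,t})$. This proves (a). By (\ref{E:poisson}),
\[
   |K_{s,t}|=\int_\bbR\Im f(\xi)\,\Re f'(\xi)\,d\xi=2\pi(t-s)\,(1+O(\gve)).
\]
Since $K_{s,t}$ shrinks to $\lambda(s)$ uniformly, we get
\[
   |K_t\setminus K_s|=2\pi|f_s'(\lambda(s))|^2(t-s)\,(1+o(1)),
\]
and the area formula follows.

Finally, the graph lies on $\bbR$ outside an interval of length $\ell$. Hence, on $\bbR$, the function $\Im f$ is $O(\gve\ell)$ and is supported in an interval of length $O(\ell)$. By (\ref{E:poisson}), $f(z)-z=O(\gve\ell)$ at $z=\lambda(t)+i\ell$. Since $|f'-1|\le\gve$, the same holds at $z=\lambda(t)$. Therefore
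\[
   \gamma(t)=f_s\bigl(\lambda(t)+O(\gve\ell)\bigr)=\gamma(s)+f_s'(\lambda(s))\bigl(\lambda(t)-\lambda(s)\bigr)+o(\ell).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
We may assume $\rho<3$. Choose $\alpha>0$ with $\alpha\le1-2\theta$ and $3\alpha/2\le\rho-3+4\theta$. We claim that for $y\le1$ and every interval $I\subset[0,T]$ of length $y^{2+\alpha}$,
\begin{equation}\label{E:equi}
   \left|\int_I\frac{du}{(z-\lambda(u))^3}\right|\lesssim y^{\alpha-1}\int_I\frac{du}{|z-\lambda(u)|^2}.
\end{equation}
If $\dist(z,\lambda(I))\ge y^{2\theta}$, this holds for the integrands. Otherwise $|z-\lambda|\lesssim y^{2\theta}$ on $I$, so the right side is $\gtrsim y^{1+2\alpha-4\theta}$. On the other hand, $(z-\lambda)^{-3}$ is a constant multiple of $\int_0^\infty\xi^2e^{i\xi(z-\lambda)}\,d\xi$. By hypothesis, the left side is therefore $\lesssim|I|^{1/2}y^{\rho-3}=y^{\rho-2+\alpha/2}$. This proves the claim.

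Suppose that $|\psi|\le1$ on $[0,r]$. We have $h_r''=h_r'\psi_r'$ and $\psi_r'=-4\int_0^rh'Z^{-3}$. Fix $y_0>0$ with $y_0^\alpha\le1/4$. The times at which $Y\ge y_0$ contribute $O(1)$ to the integral. Cut the remaining times into consecutive intervals $I=[u,u+Y_u^{2+\alpha}]$ and a shorter last interval, which contributes $O(y^{\alpha-1})$. On $I$ we have $|h-h_u|\le2Y_u^{1+\alpha}$ and $|\psi-\psi_u|\le2Y_u^\alpha$. Hence $|Z|\asymp|h_u-U|$, $Y\asymp Y_u$, and
\[
   h'Z^{-3}=h_u'\,(h_u-U)^{-3}+O\bigl(Y^{\alpha-1}|Z|^{-2}\bigr).
\]
Apply (\ref{E:equi}) at the point $h_u$ and sum over $I$. By (\ref{E:flow}),
\[
   |\psi_r'|\lesssim y^{\alpha-1}+\int_0^rY^{\alpha-1}|Z|^{-2}\lesssim y^{\alpha-1}+\int_y^\infty Y^{\alpha-2}\,dY\lesssim y^{\alpha-1}.
\]
So (\ref{E:hyp}) holds and Proposition~\ref{P:geometry} applies.
\end{proof}

From now on $\lambda=\varphi+\sigma B$, and
\[
   b=\frac1{2H}>1 .
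\]
Translating $\lambda$ only translates the hulls, so we may subtract $\sigma B(T+1)$ from $\lambda$. The process $V_r=B(T+1-r)-B(T+1)$ is again a fractional Brownian motion. We use its Mandelbrot--Van Ness representation \cite{MV} by a two-sided Brownian motion $W$,
\begin{equation}\label{E:MV}
   V_r=c_H\int_{-\infty}^r\bigl((r-u)^{H-1/2}-(-u)_+^{H-1/2}\bigr)\,dW_u .
\end{equation}
For fixed $t$ and $r\ge-1$, let $\cF_r$ be generated by $W$ up to time $T+1-t+r$. Then $U$ is adapted, and so is the backward flow from any deterministic point $z$. For $r\in[0,t]$ and $-1\le u\le r$, the variable $U_r-\bbE[U_r|\cF_u]$ is Gaussian and independent of $\cF_u$, and its variance is a constant times $(r-u)^{2H}$. By scaling, the supremum of its absolute value over $r\le u+\delta$ is at most $\delta^H$ times a random variable with Gaussian tails, uniformly in $u$ and $\delta$.

Gaussian averaging smooths the kernels in (\ref{E:flow}). If $\nu$ is standard normal, $w\in\bbH$, $s\ge0$ and $k\ge1$ is an integer, then
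\begin{equation}\label{E:gauss}
   |\bbE\,(w-s\nu)^{-k}|\lesssim(|w|+s)^{-k}.
\end{equation}
Indeed, moving the contour of integration down by one unit bounds the left side by $\sqrt e\,\bbE|w+is-s\nu|^{-k}$, and $|w|+s\le(3+|\nu|)\,|w+is-s\nu|$.

Let $y\le1/2$. Following \cite{EKY}, we write $X\prec\Xi$ if for all $\gve>0$ and $N$,
\[
   \bbP\bigl(|X|>y^{-\gve}\,\Xi\bigr)\le C_{\gve,N}\,y^N,
\]
uniformly in $t$, $z$ and any other parameters. Polynomially many such bounds, in terms of $1/y$, can be imposed simultaneously. If $|X|\le y^{-C}$ and $\Xi\ge y^C$ is deterministic, then $X\prec\Xi$ is equivalent to $\|X\|_{L^p}\lesssim y^{-\gve}\,\Xi$ for all $p<\infty$ and $\gve>0$.

For integers $j\ge1$ and $0<d\le1$, let
\[
   \bar d=\max(d,y),\qquad \Omega_j(d)=\max\{s^{\,b-j}\colon y\le s\le\bar d\,\}.
\]
This is nondecreasing in $j$ and in $d$. For $j,l\ge1$ and $k\ge2$,
\begin{equation}\label{E:Omega}
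   \Omega_j(1)\,\Omega_l(d)\le\Omega_{j+l-1}(d),\qquad \Omega_j(d)\,\bar d^{\,2-k}\le\Omega_{j+k-2}(d).
\end{equation}
The second inequality is immediate. For the first, note that $\Omega_j(1)=1$ if $j\le b$. If $j>b$, use $\Omega_j(1)=y^{b-j}$ and $\Omega_l(d)\le y^{1-l}$.

We consider complex processes $(a_r)_{0\le r\le t}$ that depend on the parameters $t$ and $z$. We say that $a\in\cA_j$ if $a$ is adapted, $a_0$ is deterministic, $|a_0|$ and the Lipschitz constant of $a$ are bounded by a fixed power of $1/y$, and
\[
   \sup_r|a_r|\prec\Omega_j(1),\qquad \sup_{0<v-u\le1}\frac{|a_v-a_u|}{\Omega_j((v-u)^H)}\prec1 .
\]
Each $\cA_j$ is a linear space and is stable under stopping. By (\ref{E:Omega}), the product of an element of $\cA_j$ and an element of $\cA_l$ lies in $\cA_{j+l-1}$. The next proposition is the main estimate.

\begin{prop}\label{P:average}
If $a\in\cA_j$ and $k\ge2$ is an integer, then the process $r\mapsto\int_0^ra_uZ_u^{-k}\,du$ belongs to $\cA_{j+k-2}$.
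\end{prop}

\begin{proof}
The integrand is bounded by a power of $1/y$. By passing to a fine grid of times, it is therefore enough to show that
\begin{equation}\label{E:goal}
   \int_u^va_rZ_r^{-k}\,dr\prec\Omega_{j+k-2}(\delta^H)
\end{equation}
for deterministic $u<v$ with $\delta=v-u\le1$.

Let $\delta_n=2^{-n}\delta$ and $d_n=\delta_n^H$, so that $\delta_n^{1/2}=d_n^{\,b}$. Let $L\ge0$ be the first index with $d_L\le y$; then $L\lesssim\log(1/y)$. For $n\le L$, cut $[u,v)$ into $2^n$ intervals $J$ of length $\delta_n$. For $r\in J$, let $r_n$ be the left endpoint of $J$ minus $\delta_n$. Also put $r_{L+1}=r$. Then
\[
   -1\le r_n\le r_{n+1}\le r,\qquad \delta_n\le r-r_n\le2\delta_n\qquad(n\le L).
\]
Extend $a$ and $h$ to negative times by their initial values, and define
\[
   G_n(w)=\bbE\bigl[(w-U_r)^{-k}\,\big|\,\cF_{r_n}\bigr],\qquad F_n(r)=a_{r_n}G_n(h_{r_n}).
\]
The dependence of $G_n$ on $r$ is suppressed. Note that $F_{L+1}(r)=a_rZ_r^{-k}$.

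Let $n\le L$ and $l\in\{n,n+1\}$, and let $w$ lie on the segment from $h_{r_n}$ to $h_{r_{n+1}}$. Then $\Im w\ge y$, and (\ref{E:gauss}) gives
\[
   |G_l(w)|\lesssim\bigl(|w-\bbE[U_r|\cF_{r_l}]|+\bar d_n\bigr)^{-k}.
\]
(For $l=L+1$ there is no averaging, but then $\bar d_n=y$.) We have $U_r-\bbE[U_r|\cF_{r_l}]\prec d_n$, and $w-h_r\prec d_n^{\,b}\le d_n$ by (\ref{E:energy}). The same reasoning applies to the derivative in $w$. Hence, simultaneously for all $r\in[u,v)$,
\begin{equation}\label{E:kernel}
   G_l(w)\prec(|Z_r|+\bar d_n)^{-k},\qquad \partial_wG_l(w)\prec(|Z_r|+\bar d_n)^{-k-1}.
\end{equation}

Write $F_{n+1}-F_n=P_n+Q_n$, where
\begin{align*}
   P_n&=a_{r_{n+1}}G_{n+1}(h_{r_{n+1}})-a_{r_n}G_{n+1}(h_{r_n}),\\
   Q_n&=a_{r_n}\bigl(G_{n+1}(h_{r_n})-G_n(h_{r_n})\bigr).
\end{align*}
By (\ref{E:kernel}), the second bound in (\ref{E:energy}) and the definition of $\cA_j$,
\[
   P_n\prec\Bigl(\Omega_j(d_n)\,\bar d_n^{\,2-k}+\Omega_j(1)\,\bar d_n^{\,b+1-k}\Bigr)|Z_r|^{-2}.
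\]
Since $\bar d_n^{\,b+1-k}\le\Omega_{k-1}(d_n)$, the first bound in (\ref{E:energy}) and (\ref{E:Omega}) give
\[
   \int_u^vP_n\,dr\prec\Omega_{j+k-2}(d_n).
\]

Next let $X_J=\int_JQ_n\,dr$ for each interval $J$ of generation $n$. This variable is determined at the right endpoint of $J$. It has conditional mean zero at time $r_n$, which lies $2\delta_n$ before that endpoint. So the $X_J$ in even positions are martingale differences, and so are those in odd positions. By (\ref{E:kernel}), the Cauchy--Schwarz inequality and (\ref{E:energy}),
\begin{equation}\label{E:square}
   \sum_J|X_J|^2\prec\Omega_j(1)^2\,\delta_n\int_u^v(|Z_r|+\bar d_n)^{-2k}\,dr\prec\bigl(\Omega_j(1)\,\bar d_n^{\,b+1-k}\bigr)^2 .
\end{equation}
Burkholder's inequality, applied in every $L^p$, now yields
\[
   \int_u^vQ_n\,dr\prec\Omega_{j+k-2}(d_n).
\]
The computation (\ref{E:square}) with $n=0$ also shows that $\int_u^vF_0\,dr\prec\Omega_{j+k-2}(d_0)$. Adding these $O(\log(1/y))$ bounds gives (\ref{E:goal}).
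\end{proof}

\begin{prop}\label{P:derivatives}
Almost surely, for all integers $M,m\ge1$ and all $\gve>0$, there is a constant $C$ such that
\[
   |f_{s,t}^{(m)}(z)|\le Cy^{-\gve}(1+y^{b-m})
\]
whenever $y\le1$ and $\max_{s\le u\le t}|\log f_{u,t}'(z)|\le M$.
\end{prop}

\begin{proof}
Fix $t$ and $z$, and stop all processes when $|\psi_r|$ reaches $M+1$. We show by induction that the stopped derivative $h^{(m)}$ belongs to $\cA_m$.

Proposition~\ref{P:average} with $a=1$ and $k=2$ gives $\psi\in\cA_1$. Since the stopped $\psi$ is bounded, $h'=e^\psi\in\cA_1$. Suppose that the claim holds up to order $m$, and let $1\le n\le m$. Differentiating (\ref{E:flow}) $n$ times shows that $\psi^{(n)}$ is a linear combination of the processes
\[
   \int_0^rh^{(n_1)}\cdots h^{(n_l)}\,Z^{-2-l}\,du,\qquad n_1+\dots+n_l=n,\quad n_1,\dots,n_l\ge1 .
\]
The product of the stopped derivatives lies in $\cA_{n-l+1}$. By Proposition~\ref{P:average}, the stopped $\psi^{(n)}$ lies in $\cA_{n+1}$. Now $h^{(m+1)}=(h'\psi')^{(m-1)}$ is a linear combination of the products $h^{(m+1-n)}\psi^{(n)}$ with $1\le n\le m$. Each of them lies in $\cA_{m+1}$, which completes the induction.

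In particular, $\sup_r|h^{(m)}_r|\prec1+y^{b-m}$ for the stopped process. For each $n$, take a grid of mesh $2^{-C'n}$ in the region
\[
   0\le t\le T,\qquad |x|\le2^n,\qquad 2^{-n-1}\le y\le2^{-n}.
\]
By the Borel--Cantelli lemma, almost surely the supremum is at most $y^{-\gve}(1+y^{b-m})$ at all points of all but finitely many grids. Let $C'$ be large, and let $(s,t,z)$ satisfy the condition of the proposition, with $(t,z)$ in the $n$-th region. Choose a neighboring grid point $(t_1,z_1)$ with $t_1\ge t$. By the polynomial bounds, the flow from $(t_1,z_1)$ is not stopped before it reaches the time $s$, and $|f^{(m)}_{s,t}(z)-f^{(m)}_{s,t_1}(z_1)|\le1$. This proves the estimate for small $y$ and $|x|\le1/(2y)$.

The remaining points cause no difficulty. If $y$ is bounded below, the polynomial bounds suffice. Outside a large disc, all $f_{s,t}$ extend analytically across $\bbR$, with $f_{s,t}(z)-z$ uniformly bounded.
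\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Proposition~\ref{P:derivatives} with $M=1$ and $m=2$ gives (\ref{E:hyp}) for every $\alpha<\min(1,b-1)$. By Proposition~\ref{P:geometry}, it only remains to improve the exponent in (b). By (\ref{E:logder}), the condition in Proposition~\ref{P:derivatives} holds for all $s,t,z$ once $M$ is large. Thus, for $m>b$ and $\beta<b$,
\[
   |f_t^{(m)}(z)|\lesssim y^{\beta-m}\qquad(y\le1,\ 0\le t\le T).
\]
By the classical theorem of Hardy and Littlewood, $f_t$ is of class $C^\beta$ on $\overline\bbH$ for every non-integer $\beta<b$, uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Let $B^{(n)}$ be independent fractional Brownian motions with Hurst indices $H_n\downarrow0$. Choose $\sigma_n>0$ so small that $\sum\sigma_nB^{(n)}$ converges uniformly almost surely, and let $\mu$ be its law. For each $n$, apply Theorem~\ref{T1} conditionally on all the other terms.
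\end{proof}

We now prove that the exponent is sharp. The idea is to push the driving function slightly each time it passes under a given point. The pushes are almost invisible to the Gaussian measure, but their effects on $f_t$ add up.

\begin{proof}[Proof of Theorem~\ref{T3}]
Suppose that, for some $\beta>b$, the curve $\partial D_t$ is of class $C^\beta$ with positive probability. We may assume that $\beta$ is not an integer. By the Kellogg--Warschawski theorem \cite[Theorem~3.6]{P}, $f_t$ is then of class $C^\beta$ up to the boundary. Fix an integer $m>\beta$, a number $\gve>0$ with $b+2\gve<\beta$, and $H'<H$ with $(2b+\gve)H'>1$. Let $\eta\in(0,1/10)$ be small, depending only on $m$.

Translate so that $\lambda(t)=0$. Then $U/\sigma$ is a fractional Brownian motion, and we represent it as in (\ref{E:MV}). We regard the Loewner maps as functions of the path $U$. Given $r_1\in(0,t)$, $x\in\bbR$ and $M>1$, let $E$ be the closed set of paths with the following properties.
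\begin{itemize}
\item[(i)] $|f_t^{(m)}(x+iy)|\le My^{\beta-m}$ and $\Im h_{r_1}(x+iy)\ge1/M$ for $y\le1/M$.
\item[(ii)] $|U_v-U_u|\le M|v-u|^{H'}$ for all $u,v$, and $|f_t'|\ge1/M$ on $\bbH$.
\item[(iii)] For $r\le r_1$, we have $|\psi_r|\le\eta$ on $\bbH$, and $|f'_{t-r}(w)/f_t'(w_1)-1|\le\eta$ for all $w,w_1\in\bbH$ with $|w-w_1|\le3\sqrt{r_1}$.
\end{itemize}
Almost every path for which $f_t$ is of class $C^\beta$ lies in such a set with rational parameters. Indeed, (iii) holds for small $r_1$ by (\ref{E:logder}) and the uniform continuity of $\log f_s'(z)$ in $(s,z)$. Since $K_{t-r_1,t}$ is not empty, there is then a rational $x$ with $\Im h_{r_1}(x)>0$. Finally, take $M$ large. So we may fix $r_1,x,M$ with $\bbP(U\in E)>0$.

For small $y$, let $z=x+iy$ and
\[
   \delta=y^{2b+\gve},\qquad n=\Bigl\lfloor\frac{y^2}{40\,\delta}\Bigr\rfloor,\qquad A=y^\gve\delta^Hn^{-1/2}=o(y).
\]
Fix a smooth function $\chi\ge0$, supported in $(0,1)$, with integral one. We construct a path $\widetilde U=U+q$ successively on the intervals $J_j=[j\delta,(j+1)\delta]$. Tildes will refer to the maps driven by $\widetilde U$, and $\widetilde Z_r=\widetilde h_r(z)-\widetilde U_r$. Call $J_j$ \emph{active} if $J_j\subset[0,r_1]$, $|\widetilde Z_{j\delta}|\le5y$, and fewer than $n$ earlier intervals are active. Put $q_r=A\chi(r/\delta-j)$ on active intervals, and $q_r=0$ elsewhere.

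The process $q$ is adapted. We have $q_r=\sigma c_H\int_0^r(r-u)^{H-1/2}p_u\,du$, where $p$ is a constant multiple of the Riemann--Liouville derivative of $q$ of order $H+1/2$. So $p$ is adapted as well, and the inequality of H\"older and the formula of Plancherel give the deterministic bound
\[
   \|p\|_{2}^2\lesssim\|q\|_2^{1-2H}\,\|\partial_rq\|_2^{1+2H}\lesssim A^2n\,\delta^{-2H}=y^{2\gve}.
\]
The path $\widetilde U$ arises from $U$ by adding the drift $p$ to $W$. By Girsanov's theorem, the total variation distance between the laws of $\widetilde U$ and $U$ tends to zero with $y$. Also $q\to0$ uniformly. Approximating the indicator of $E$ in $L^1$ of the law of $U$ by bounded continuous functions, we conclude that
\[
   \bbP(U\in E,\ \widetilde U\in E)\to\bbP(U\in E)>0\qquad(y\to0).
\]
We will show that $U$ and $\widetilde U$ cannot both lie in $E$ when $y$ is small. Suppose that they do.

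We first check that exactly $n$ intervals are active. By (i), $\widetilde Y$ reaches $2y$ at some time $\tau<r_1$. By (\ref{E:flow}) and (iii),
\[
   \int_0^\tau\frac{dr}{|\widetilde Z|^2}=\frac{\log2}{2},\qquad
   \int_0^\tau\frac{\widetilde Y^2}{|\widetilde Z|^4}\,dr=\frac{\log2-\Re\widetilde\psi_\tau}{4}\ge\frac{\log2-\eta}{4}.
\]
The times with $|\widetilde Z|>\sqrt5\,\widetilde Y$ contribute at most $(\log2)/10$ to the second integral, and its integrand is at most $y^{-2}$. Hence $|\widetilde Z|\le2\sqrt5\,y$ on a subset of $[0,\tau]$ of measure at least $y^2/20$. By (ii), $\widetilde Z$ varies by at most $M\delta^{H'}+2\delta/y=o(y)$ on each $J_j$. So $|\widetilde Z_{j\delta}|\le5y$ for every $J_j$ that meets this subset, and $n$ intervals are active. It follows that $\int q\,dr=An\delta$, and that $|\widetilde Z_r|\le6y$ wherever $q_r\ne0$.

Differentiating $f_{t-r}(\widetilde h_r(\zeta))$ in $r$ gives, for $\zeta\in\bbH$,
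\[
   \widetilde f_t(\zeta)-f_t(\zeta)=-2\int_0^{r_1}\frac{q_r\,f'_{t-r}(\widetilde h_r(\zeta))}{(\widetilde h_r(\zeta)-U_r)(\widetilde h_r(\zeta)-\widetilde U_r)}\,dr .
\]
Let $z_1=z+iy/\eta$ and $|\zeta-z_1|=y/(2\eta)$, and consider a time $r$ with $q_r\ne0$. By (iii), $\widetilde h_r(\zeta)-\widetilde h_r(z)=(\zeta-z)(1+O(\eta))$. Since $|\widetilde Z_r|\le6y$ and $q_r=o(y)$, both factors in the denominator equal $(\zeta-z)(1+O(\eta))$. Since $\widetilde Y_r\le6y$, formula (\ref{E:flow}) and the Cauchy--Schwarz inequality give $|\widetilde h_r(z)-z|\le2\sqrt{r_1}$. So (iii) yields $f'_{t-r}(\widetilde h_r(\zeta))=f_t'(z)(1+O(\eta))$. As $q\ge0$, we obtain
\[
   \widetilde f_t(\zeta)-f_t(\zeta)=-\frac{2f_t'(z)\,An\delta}{(\zeta-z)^2}\,(1+O(\eta)),
\]
with an absolute constant in the error term. If $\eta$ is small enough in terms of $m$, Cauchy's formula on this circle and (ii) show that
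\[
   |\widetilde f_t^{(m)}(z_1)-f_t^{(m)}(z_1)|\gtrsim An\delta\,y^{-m-2}\asymp y^{\gve-m-1}\delta^{H+1/2}\ge y^{b+2\gve-m}.
\]
By (i), the left side is $O(y^{\beta-m})$. Since $b+2\gve<\beta$, this is a contradiction for small $y$.
\end{proof}

\end{document}
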